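\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathcal T}
\newcommand{\Nn}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\En}{\mathcal J}
\newcommand{\R}{\mathbb R}
\newcommand{\MG}{\mathrm{MG}}
\newcommand{\jump}[1]{[\![#1]\!]}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\mm}{mm}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Uniform monotone multigrid for obstacle problems and their
$hp$-Discontinuous Galerkin approximations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when the standard monotone multigrid method for obstacle
problems converges at a mesh-independent rate from every feasible initial
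guess. In dimension $d\ge2$ this happens if and only if the cycle index
exceeds $2^{d-2}$, and one smoothing step is enough. Discrete obstacle
problems with $N$ unknowns can therefore be solved to relative accuracy
$\tau$ in $O(N\log(1/\tau))$ operations. For high order Discontinuous
Galerkin schemes we construct an iteration whose rate is also independent of
the polynomial degree and of the penalization coefficient, and whose cost is
of the order of one sum-factorized operator evaluation. Both results rest on
splitting a function into a conforming or coarse part and a nodal remainder
in a way that respects all pointwise bounds.
\end{abstract}

\noindent\textbf{Key words.} obstacle problem, monotone multigrid,
discontinuous Galerkin method, high order discretizations, uniform convergence.

\section{Introduction}
Multigrid methods solve linear elliptic problems at a rate independent of the
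mesh size, with a cost per step proportional to the number $N$ of unknowns.
They were extended to obstacle problems more than forty years ago
\cite{BC,HM,Mandel}, and the extensions often behave just as well in
practice, cf.\ \cite{GK,BF}. A matching theory has been missing. The
difficulty is that the contact set is unknown, changes during the iteration,
and is not resolved by the coarse grids: one fine node in contact can block a
coarse basis function.

For low order elements, the standard monotone multigrid method was introduced
and shown to converge in \cite{Mandel}. Asymptotic rates, valid once the
contact set has been identified, are given in \cite{Kornhuber}. Global rates
for this method and related ones are proved in \cite{Tai,Badea}; see also the
survey \cite{GK}. With $l$ levels they have the form $1-c\,l^{-r}$, $r>0$, in
two dimensions, and they deteriorate like a power of the mesh size in three.
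Optimal complexity is obtained in \cite{Schoberl} when the constraints act on
the boundary only. For graph Laplacians with sign constraints, the randomized
algorithm of \cite{CPW} needs $N\,\mathrm{polylog}(N)\log(1/\tau)$ operations
on a sparse graph to reach relative accuracy $\tau$. We know of no earlier
proof of a global mesh-independent rate at linear cost for obstacles in the
volume when $d\ge2$.

In the high order case the constraints are usually imposed at the
Gauss-Legendre-Lobatto (GLL) nodes \cite{KS}. A fast solver for a different
$hp$-discretization is studied in \cite{Papadopoulos}, but the convergence
results known to us that are uniform in the degree $p$ concern linear
problems. For Discontinuous Galerkin (DG) schemes we mention
\cite{BCCD,ASVZ,Pazner,PK,LZ}. Our starting point is the idea of Antonietti,
Sarti, Verani and Zikatanov \cite{ASVZ}. They view the DG scheme as a nearly
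singular problem and split off the kernel of the penalty term, which is the
conforming subspace. The remainder lives on the GLL nodes of the element
boundaries, where pointwise relaxation is uniformly effective.

Here we carry this idea over to obstacle problems. The nodal average used in
\cite{ASVZ} does not respect pointwise bounds, so we replace it by a limiter
of the kind used for nested grids in \cite{Mandel,Tai}. The splitting stays
uniformly stable. Repeating it leads from the DG space to a uniform low order
grid, and then down the multigrid hierarchy. We obtain three results.
\begin{itemize}
\item The standard monotone multigrid method with cycle index
$\gamma>2^{d-2}$ reduces the energy error in every cycle by a factor
independent of the mesh, the data and the iterate
(Theorem~\ref{thm:mg}). This covers the W-cycle for $d=2$ and $\gamma=3$ for
$d=3$, both of linear cost.
\item The threshold is exact (Theorem~\ref{thm:sharp}). In particular, the
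W-cycle is not uniform for $d=3$.
\item For $hp$-DG schemes there is an iteration of cost $O(pN)$ whose rate is
independent of the mesh size, the degree, the penalization coefficient and
the obstacles (Theorem~\ref{thm:main}).
\end{itemize}
The first proof weighs the loss incurred over a fixed number of levels
against the number of recursive calls. This balance is familiar from
algebraic multilevel iterations \cite{Vassilevski} and is also used in
\cite{CPW}. The new point is to make it work for the unmodified cycle, in
which every call sees different obstacles. Our constants are pessimistic and
are not meant to predict observed rates.

Section~\ref{sec:model} describes the discrete problems, and
Section~\ref{sec:gll} collects what we need about GLL grids. The space
decompositions are given in Section~\ref{sec:dec}. The solvers are defined
and analyzed in Section~\ref{sec:solver}, and Section~\ref{sec:sharp}
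contains the lower bound. One technical proof is deferred to the Appendix.

\section{Model problem and discretizations}\label{sec:model}
We write $x\lesssim y$ for $x\le Cy$, and $x\approx y$ when
$x\lesssim y\lesssim x$. Constants may depend on $d$, on the initial mesh, on
the constants in \eqref{eq:dg} and on the cycle parameters
$\gamma,\nu_1,\nu_2$ of Section~\ref{sec:cycle}. They never depend on levels,
on $h$, $p$, $\alpha$, on the load, on the obstacles or on the iterate.

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded Lipschitz polyhedron. We
denote the $L^2(\Omega)$ norm by $\|\cdot\|$, set
$a(u,v):=\int_\Omega\nabla u\cdot\nabla v\,dx$ and $\|v\|_a^2:=a(v,v)$, and
extend functions in $H^1_0(\Omega)$ by zero. The obstacle problem is to
minimize $\frac12a(v,v)-f(v)$ over all $v\in H^1_0(\Omega)$ with
$\underline\psi\le v\le\overline\psi$. Either obstacle may be infinite.

Let $\T_0$ be a conforming partition of $\Omega$ into simplices or into
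parallelepipeds, with at least one interior vertex. Uniform refinement (by
Freudenthal's rule for simplices) gives shape-regular, quasi-uniform meshes
$\T_k$ of size $\approx h_k:=2^{-k}$. Let $V_k\subset H^1_0(\Omega)$ be the
piecewise linear or multilinear functions on $\T_k$, let $\Nn_k$ be the
interior vertices and $\phi_{k,x}$, $x\in\Nn_k$, the hat functions. With
$|v|_k:=h_k^{-1}\|v\|$, the following standard estimates hold for $v\in V_k$,
cf.\ \cite{Xu}:
\begin{align}
\|v\|_a^2&\lesssim|v|_k^2\approx\sum_{x\in\Nn_k}v(x)^2\|\phi_{k,x}\|_a^2,
\label{eq:inv}\\
\|v\|_a&\lesssim\|w\|_a+h_k^{-1}\|v-w\|&&\forall w\in H^1_0(\Omega),
\label{eq:clem}\\
|a(e,v)|&\lesssim2^{-(k-j)/2}\|e\|_a|v|_k&&\forall e\in V_j,\ j\le k.
\label{eq:scs}
\end{align}
Estimate \eqref{eq:clem} follows by inserting a Cl\'ement interpolant of $w$,
and holds on any shape-regular quasi-uniform mesh. Estimate \eqref{eq:scs}
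follows by integrating by parts on the elements of $\T_j$.

For the high order schemes we take $d=2,3$, a mesh $\T_L$ of parallelepipeds,
$h:=h_L$ and $p\ge2$. The space $V_{hp}$ consists of the discontinuous
functions that are, on each element, affine images of polynomials of degree
at most $p$ in each variable on $[0,1]^d$. We put $N:=\dim V_{hp}$. We
consider any symmetric bilinear form with
\begin{equation}\label{eq:dg}
\A(v,v)\approx\sum_{\kappa\in\T_L}\|\nabla v\|_{L^2(\kappa)}^2
+\alpha\frac{p^2}{h}\sum_F\|\jump v\|_{L^2(F)}^2\qquad\forall v\in V_{hp}.
\end{equation}
Here $\alpha\ge1$, $F$ runs over all faces, and $\jump v$ is the jump, or the
trace if $F\subset\partial\Omega$. The LDG form and, for $\alpha$ large
enough, the SIPG form satisfy \eqref{eq:dg}, see \cite[Lemma~2.1]{ASVZ}.
Their matrices can be applied in $O(pN)$ operations by sum factorization.
The polynomial inverse and trace inequalities give, cf.\
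\cite[Lemma~2.2]{ASVZ},
\begin{equation}\label{eq:eig}
\A(v,v)\lesssim\alpha p^4h^{-2}\|v\|^2\qquad\forall v\in V_{hp}.
\end{equation}

Let $(V,b)$ be $(V_l,a)$ with the hat basis, or $(V_{hp},\A)$ with the
elementwise Lagrange basis at the GLL nodes. The \emph{discrete obstacle
problem} is to minimize $\En(v):=\frac12b(v,v)-f(v)$ over those $v\in V$
whose coefficients $v_i$ lie in prescribed nonempty closed intervals. We
call its solution $u^*$.

It is convenient to work with corrections. Let $V$ be any finite dimensional
space with a fixed basis and an inner product $b$. A \emph{box} is a set
$B=\{v\in V:v_i\in B_i\ \forall i\}$, where the $B_i$ are closed intervals
containing $0$. A \emph{box problem} reads
\begin{equation}\label{eq:box}
\text{minimize}\quad E(v):=\tfrac12b(v,v)+g(v)\quad\text{over }v\in B,
\end{equation}
with $g$ linear. Its solution $w$ satisfies $E(w)\le0$ and
\begin{equation}\label{eq:strong}
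\tfrac12b(v-w,v-w)\le E(v)-E(w)\qquad\forall v\in B.
\end{equation}
A \emph{$\rho$-solver} for $(V,b)$ is an algorithm that, for all $g$ and $B$,
returns $v\in B$ with $E(v)\le\rho E(w)$. If $u$ is feasible for the discrete
obstacle problem, then minimizing $\En(u+v)-\En(u)$ is a box problem. Hence a
$\rho$-solver generates feasible iterates with
\begin{equation}\label{eq:rate}
\En(u^{n+1})-\En(u^*)\le(1-\rho)\big(\En(u^n)-\En(u^*)\big),\qquad n\ge0.
\end{equation}
By \eqref{eq:strong}, this energy error also bounds
$\frac12b(u^n-u^*,u^n-u^*)$.

\section{Gauss-Legendre-Lobatto nodes and subgrids}\label{sec:gll}
We use three known facts. First, the GLL nodes $0=t_0<\dots<t_p=1$ are
symmetric about $1/2$ and satisfy, cf.\ \cite{BCD},
\begin{equation}\label{eq:spacing}
t_i-t_{i-1}\approx\min(i,p+1-i)/p^2.
\end{equation}
Second, if $\mathsf w_{\kappa,\xi}$ is the quadrature weight of the node
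$\xi$ of the element $\kappa$, then, cf.\ \cite[Section~3]{ASVZ},
\begin{equation}\label{eq:mass}
\|v\|^2\approx\|v\|_{0,p}^2:=\sum_\kappa\sum_\xi
\mathsf w_{\kappa,\xi}\,v|_\kappa(\xi)^2\qquad\forall v\in V_{hp}.
\end{equation}
Third, let $V^C_{hp}:=V_{hp}\cap H^1_0(\Omega)$, and let
$W_0\subset H^1_0(\Omega)$ be the piecewise multilinear functions on the grid
formed by the GLL nodes. If $\tilde v\in W_0$ has the same nodal values as
$v\in V^C_{hp}$, then \cite{Canuto,Pazner}
\begin{equation}\label{eq:femsem}
\|v\|_a\approx\|\tilde v\|_a.
\end{equation}

The GLL grid is anisotropic, and we thin it out until it is quasi-uniform;
related dyadic grids appear in \cite{BCCD,BCD}. Let
$J:=\lfloor\log_2(p/2)\rfloor$ and $i^*:=\min(i,p-i)$. For $0\le j\le J$ set
$\delta_j:=2^j/p^2$ and
\[
Y_j:=\{0,1\}\cup\big\{t_i:\ i^*\ge1,\ \big((i^*-1)^2,(i^*)^2\big]
\text{ contains a multiple of }2^j\big\}.
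\]
These grids are symmetric and nested, and $Y_0$ is the GLL grid. We call
$t_i$ \emph{$j$-outer} if $i^*\le2^j$, and \emph{$j$-inner} otherwise.

\begin{lemma}\label{lem:grid}
Every $j$-inner point belongs to $Y_j$ together with its two neighbors in
$Y_0$. The intervals of $Y_j$ adjacent to a $j$-outer point have length
$\approx\delta_j$. All intervals of $Y_j$ have length $\gtrsim\delta_j$ and
$\lesssim1/p$.
\end{lemma}
\begin{proof}
If $i^*\ge2^j$, then $((i^*-1)^2,(i^*)^2]$ contains at least $2^j$ integers,
so $t_i\in Y_j$. This proves the first claim. By \eqref{eq:spacing}, it also
settles the intervals between $t_{2^j}$ and $t_{p-2^j}$. By symmetry it
remains to consider consecutive points $t_i,t_k$ of $Y_j$ with $i<k\le2^j$,
for which $t_k-t_i\approx(k^2-i^2)/p^2$. There is no multiple of $2^j$ in
$(i^2,(k-1)^2]$, so $k^2-i^2\le2^j+2k\le3\cdot2^j$. If $i=0$, then
$k^2\ge2^j$. If $i\ge1$, then $((i-1)^2,k^2]$ contains two multiples of
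$2^j$, so $2^j\le k^2-(i-1)^2\le2(k^2-i^2)$.
\end{proof}

Mapping $Y_j^d$ to each element gives a conforming grid of $\Omega$. Let
$W_j\subset H^1_0(\Omega)$ be the piecewise multilinear functions on it, with
hat functions $\varphi_{j,x}$, and let $\eta_j:=h\delta_j$. Then
$W_0\supset\dots\supset W_J$, and scaling on each cell gives
\begin{equation}\label{eq:invW}
\|z\|_a^2\lesssim\eta_j^{-2}\|z\|^2\approx
\eta_j^{-2}\sum_xz(x)^2\int_\Omega\varphi_{j,x}\qquad\forall z\in W_j.
\end{equation}
The grid of $W_J$ is shape-regular and quasi-uniform, of size
$\eta_J\approx h/p\approx h_{L+J}$. Let $I:V_{L+J}\to W_J$ be nodal
interpolation. On each cell $Q$ of this grid,
$\|\nabla Iy\|_{L^\infty(Q)}\lesssim\|\nabla y\|_{L^\infty(Q)}$. The two mesh
sizes being comparable, we get
\begin{equation}\label{eq:I}
\|Iy\|_a\lesssim\|y\|_a\qquad\forall y\in V_{L+J}.
\end{equation}

\section{Space decompositions that respect pointwise bounds}\label{sec:dec}
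We need splittings whose components are admissible corrections whenever their
sum is. Let $P:U\to V$ be a linear map between spaces with fixed bases. We
call $P$ \emph{monotone} if its matrix has nonnegative entries and row sums
at most one. Inclusions between nested low order spaces, the interpolation
$I$ and the inclusion $V^C_{hp}\subset V_{hp}$ are monotone in the nodal
bases. The \emph{restriction} of a box $B\subset V$ is the box $RB\subset U$
given by
\[
(RB)_j:=\bigcap_{i:\,P_{ij}>0}B_i,
\]
an empty intersection being $\R$. We say that $y\in U$ is \emph{subordinate}
to $w\in V$, and write $y\preceq w$, if $y_j$ lies between $0$ and $w_i$
whenever $P_{ij}>0$. Under composition of monotone maps, restrictions compose
and $\preceq$ is transitive.

For a nonempty compact set $S\subset\R$, let $\mm S$ be the point of the
convex hull of $S$ closest to $0$. If $P$ has no zero column, the
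\emph{limiter} $M:V\to U$ is the nonlinear map
\[
(Mw)_j:=\mm\{w_i:\ P_{ij}>0\}.
\]
Clearly $Mw\preceq w$. For nested grids, $R$ is the restriction of
\cite{Mandel}, and $M$ is a form of the nonlinear interpolation of
\cite{Tai}.

\subsection{Technical results}
\begin{lemma}\label{lem:sub}
Let $P$ be monotone and $B$ a box. Then $P(RB)\subset B$. If $y\preceq w$,
then $(w-Py)_i$ lies between $0$ and $w_i$ for all $i$. If moreover $w\in B$,
then $y\in RB$ and $w-Py\in B$.
\end{lemma}
\begin{proof}
The number $(Py)_i$ is a convex combination of $0$ and of the $y_j$ with
$P_{ij}>0$. Each $B_i$ is an interval containing $0$. All claims follow.
\end{proof}

Consider the limiter $M:V_k\to V_{k-1}$. At any vertex of $\T_{k-1}$,
boundary vertices included, $Mv$ lies between the extreme values of $v$ on
the adjacent elements. The other values of $Mv$ are convex combinations of
these. By the intermediate value theorem, there is a constant $c_0$ such that
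\begin{equation}\label{eq:shift}
\forall v\in V_k\ \ \forall x\in\R^d\ \ \exists x'\in\R^d:\qquad
(Mv)(x)=v(x'),\quad|x-x'|\le c_0h_k.
\end{equation}
We take $c_0$ so large that the elements of $\T_k$ have diameter at most
$c_0h_k$. Let $(\osc_rv)(x)$ be the difference between the maximum and the
minimum of $v$ on the closed ball of center $x$ and radius $r$, and set
\[
\mu:=d-2\ \text{ if }d\ge3,\qquad\mu:=1/2\ \text{ if }d=2.
\]

\begin{lemma}\label{lem:osc}
Let $v\in H^1_0(\Omega)$ be piecewise linear or multilinear on a
shape-regular quasi-uniform mesh of size $\eta$, whose elements have diameter
at most $r$. Then $\|\osc_rv\|^2\lesssim(r/\eta)^\mu r^2\|v\|_a^2$.
\end{lemma}
\begin{proof}
Let $q:=2d/\mu$, so that $H^1\subset L^q$ on balls. For $x\in\Omega$, let $G$
be the ball of center $x$ and radius $2r$, and $\bar v$ the mean of $v$ on
$G$. An inverse inequality on the elements contained in $G$ and the
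Sobolev-Poincar\'e inequality give
\[
(\osc_rv)(x)\lesssim\eta^{-d/q}\|v-\bar v\|_{L^q(G)}
\lesssim(r/\eta)^{\mu/2}r^{1-d/2}\|\nabla v\|_{L^2(G)}.
\]
We square and integrate in $x$.
\end{proof}

The analogue for the thinned GLL grids is proved in the Appendix.

\begin{lemma}\label{lem:aniso}
For $w\in W_0$, let $w_0:=w$ and $w_j:=Mw_{j-1}\in W_j$. Then
\[
\|w_{j-1}-w_j\|^2\lesssim2^j\eta_j^2\|w\|_a^2,\qquad1\le j\le J.
\]
\end{lemma}

\subsection{Splitting of the DG space}
As in \cite{ASVZ}, let $V^B_{hp}\subset V_{hp}$ be spanned by the basis
functions of the nodes on the element boundaries. The next theorem is the
constrained version of \cite[Theorem~4.4]{ASVZ}.

\begin{theorem}\label{thm:dg}
Every $w\in V_{hp}$ can be written as $w=w^B+w^C$, where $w^B\in V^B_{hp}$
and $w^C\in V^C_{hp}$ are subordinate to $w$ and
\[
\alpha p^4h^{-2}\|w^B\|_{0,p}^2+\|w^C\|_a^2\lesssim\A(w,w).
\]
\end{theorem}
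\begin{proof}
Let $w^C:=Mw$ and $w^B:=w-w^C$. At a node interior to an element the limiter
acts on a single value, so $w^B\in V^B_{hp}$. Subordination follows from
Lemma~\ref{lem:sub}.

Let $\mathsf Qw\in V^C_{hp}$ be the Oswald interpolant. It vanishes on
$\partial\Omega$ and equals the mean of the values $w|_\kappa(\xi)$,
$\kappa\ni\xi$, at the other nodes. By \cite[Lemma~3.2]{BE}, see also
\cite[Lemma~4.3]{ASVZ},
\[
\|w-\mathsf Qw\|^2\lesssim\frac h{p^2}\sum_F\|\jump w\|_{L^2(F)}^2.
\]
At a node $\xi\notin\partial\Omega$, the value $w^C(\xi)$ lies in the convex
hull of the values $w|_{\kappa'}(\xi)$. On $\partial\Omega$ both $w^C$ and
$\mathsf Qw$ vanish. In either case
\[
\big|w^B|_\kappa(\xi)\big|\le
2\max_{\kappa'\ni\xi}\big|(w-\mathsf Qw)|_{\kappa'}(\xi)\big|.
\]
Boundedly many elements contain $\xi$, and by symmetry of the GLL rule the
weights of $\xi$ in these elements are comparable. Thus
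$\|w^B\|_{0,p}\lesssim\|w-\mathsf Qw\|_{0,p}$, and the bound for $w^B$
follows from \eqref{eq:mass} and \eqref{eq:dg}. Finally, by \eqref{eq:dg} and
\eqref{eq:eig},
$\|w^C\|_a^2\lesssim\A(w,w)+\A(w^B,w^B)\lesssim\A(w,w)$.
\end{proof}

\subsection{Splitting of the conforming space}
In \cite{ASVZ} the conforming part is split into vertex patches and the
coarse space $V_L$. In our setting, contact at the mesh vertices alone can
block all of $V_L$. We pass instead to $V_{L+J}$, whose dimension is
$\approx N$.

For $j<J$, let $Z_j\subset W_j$ be spanned by the hat functions of the nodes
having at least one $(j+1)$-outer reference coordinate. Let $Z_J:=W_J$. Then
\begin{equation}\label{eq:dimZ}
\dim Z_j\lesssim2^jN/p,\qquad0\le j\le J.
\end{equation}

\begin{theorem}\label{thm:conf}
Every $w\in W_0$ can be written as $w=\sum_{j=0}^Jz_j+Iy$, where
$z_j\in Z_j$ and $y\in V_{L+J}$ are subordinate to $w$ and
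\[
\eta_j^{-2}\|z_j\|^2\lesssim2^j\|w\|_a^2,\qquad\|y\|_a^2\lesssim2^J\|w\|_a^2.
\]
\end{theorem}
\begin{proof}
With the functions of Lemma~\ref{lem:aniso}, put $z_j:=w_j-w_{j+1}$ for
$j<J$; that lemma gives the required bound. If all coordinates of a node are
$(j+1)$-inner, its hat function is the same in $W_j$ and $W_{j+1}$ by
Lemma~\ref{lem:grid}, and $z_j$ vanishes there. So $z_j\in Z_j$. Summing the
bounds gives $\|w-w_J\|\lesssim2^{J/2}\eta_J\|w\|_a$. Estimate
\eqref{eq:clem} on the grid of $W_J$ then yields
$\|w_J\|_a^2\lesssim2^J\|w\|_a^2$.

Define $y\in V_{L+J}$ by $y(x):=\mm w_J(\supp\phi_{L+J,x})$ for
$x\in\Nn_{L+J}$, and let $z_J:=w_J-Iy$. Then $y\preceq w_J$ with respect to
$I$. At every point, the values of $y$ and $Iy$ lie between the extreme
values of $w_J$ on a ball of radius $C\eta_J$ around it. By
Lemma~\ref{lem:osc},
\[
\|y-w_J\|+\|z_J\|\lesssim\eta_J\|w_J\|_a,
\]
and \eqref{eq:clem} gives $\|y\|_a\lesssim\|w_J\|_a$. Subordination to $w$
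follows from Lemma~\ref{lem:sub} and transitivity.
\end{proof}

\section{Construction and analysis of the solvers}\label{sec:solver}
\subsection{Parallel subspace correction for box problems}
The following lemma turns a subordinate splitting into a solver. It is a
weighted, inexact variant of known results on convex minimization, cf.\
\cite{Tai,Park}.

\begin{lemma}\label{lem:psc}
Let $P_j:U_j\to V$ be monotone, and let $b_j$ be inner products on $U_j$ with
$b(P_jy,P_jy)\le b_j(y,y)$. Let $\sum_j\theta_j=1$ with $\theta_j\ge1/K>0$.
Assume that every $w\in V$ can be written as $w=\sum_jP_jy_j$ with
\[
y_j\preceq w,\qquad\sum_j\theta_j^{-1}b_j(y_j,y_j)\le K\,b(w,w).
\]
Given \eqref{eq:box}, let $c_j$ be the output of a $\rho$-solver for
$E_j(y):=\frac12b_j(y,y)+g(P_jy)$ on the restriction of $B$ to $U_j$. Then
returning $v:=\sum_j\theta_jP_jc_j$ defines a $(\rho/K)$-solver for $(V,b)$.
\end{lemma}
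\begin{proof}
By Lemma~\ref{lem:sub} and convexity, $v\in B$. Split the solution $w$ of
\eqref{eq:box} as in the assumption. Since $K\theta_j\ge1$, the function
$y_j/(K\theta_j)$ belongs to the restricted box. Therefore
\[
E(v)\le\sum_j\theta_jE_j(c_j)
\le\rho\sum_j\theta_jE_j\Big(\frac{y_j}{K\theta_j}\Big)
=\frac\rho K\Big(g(w)+\frac1{2K}\sum_j\frac{b_j(y_j,y_j)}{\theta_j}\Big)
\le\frac\rho KE(w).\qedhere
\]
\end{proof}

If $b_j$ is diagonal, the corresponding problem is solved exactly by one
projected Jacobi step, at cost $O(\dim U_j)$.

\subsection{The monotone multigrid cycle}\label{sec:cycle}
Consider a box problem for $(V_k,a)$ and a function $c\in B$. A \emph{sweep}
of the projected Gauss-Seidel method visits each $x\in\Nn_k$ once, in any
order, and replaces $c$ by the minimizer of $E$ on $B\cap(c+\R\phi_{k,x})$.
Fix integers $\gamma\ge1$, $\nu_1\ge1$ and $\nu_2\ge0$. The standard monotone
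multigrid cycle $\MG_k(g,B)$ is the following, cf.\ \cite{Mandel,GK}.
\begin{enumerate}
\item Set $c:=0$ and perform $\nu_1$ sweeps.
\item If $k\ge1$, set $B':=R(B-c)\subset V_{k-1}$ and $y:=0$. Repeat $\gamma$
times
\[
y\leftarrow y+\MG_{k-1}\big(g+a(c+y,\cdot),\,B'-y\big),
\]
and then set $c\leftarrow c+y$.
\item Perform $\nu_2$ sweeps and return $c$.
\end{enumerate}
The V-cycle has $\gamma=1$ and the W-cycle has $\gamma=2$. If $\gamma<2^d$,
one cycle costs $O(\dim V_k)$ operations.

\subsection{Definition of the global solver}\label{sec:global}
For the $hp$-DG problem we take $\gamma=3$, so that $2^{d-2}<\gamma<2^d$ for
$d=2,3$. Below, $C_*$ is a fixed constant, large enough for the forms to
satisfy the condition $b(P_jy,P_jy)\le b_j(y,y)$ of Lemma~\ref{lem:psc}. It
exists by \eqref{eq:eig} and \eqref{eq:mass}--\eqref{eq:I}.

The solver $S_C$ for $(W_0,a)$ is the method of Lemma~\ref{lem:psc} with the
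subspaces $U_j:=Z_j$, $0\le j\le J$, and with $U_{J+1}:=V_{L+J}$,
$P_{J+1}:=I$. The forms are
\[
b_j(z,z):=C_*\eta_j^{-2}\sum_xz(x)^2\int_\Omega\varphi_{j,x}\quad(j\le J),
\qquad b_{J+1}:=C_*a,
\]
and the weights $\theta_j$ are proportional to $2^{j/2}$. The diagonal
problems are solved exactly, and one cycle $\MG_{L+J}$ is applied to the last
one. (Scaling the form of a box problem amounts to rescaling $g$.)

The solver $S_{DG}$ for $(V_{hp},\A)$ is the method of Lemma~\ref{lem:psc}
with the subspaces $V^B_{hp}$ and $V^C_{hp}$, equal weights, and
\[
b_B(z,z):=C_*\alpha p^4h^{-2}\|z\|_{0,p}^2,\qquad
b_C(v,v):=C_*\|\tilde v\|_a^2.
\]
The first problem is diagonal. The second is a box problem in $W_0$, to which
we apply $p$ iterations of $S_C$.

\subsection{Convergence estimates: subspace solvers}
We begin with the low order result, which holds for every $d\ge2$ and for
both types of elements.

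\begin{theorem}\label{thm:mg}
If $\gamma>2^{d-2}$, there is $\rho>0$, independent of $l$, such that $\MG_l$
is a $\rho$-solver for $(V_l,a)$. Thus \eqref{eq:rate} holds for all loads,
obstacles and feasible initial guesses. If also $\gamma<2^d$, the energy
error is reduced by any factor $\tau\in(0,1/2]$ in
$O(\dim V_l\,\log(1/\tau))$ operations.
\end{theorem}
\begin{proof}
Let $\rho_l\in[0,1]$ be the largest number for which $\MG_l$ is a
$\rho_l$-solver. We will show that $\rho_l\gtrsim4^{-l}$, and that there are
$m\ge1$ and $\varepsilon_0>0$ with
\begin{equation}\label{eq:rec}
\rho_l\ge\min\{\varepsilon_0^2,\rho_{l-m}\}\qquad\forall l\ge m.
\end{equation}
The theorem then follows by induction. Take a box problem on level $l$ with
solution $w$. The case $E(w)=0$ is trivial. Otherwise we scale $g$ and $B$ by
a common factor so that $E(w)=-1$. Let $-\varepsilon^2$, with
$0\le\varepsilon\le1$, be the energy of the output of the cycle.

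\medskip\noindent\emph{Step 1: states and sweeps.}
Unroll the recursion, and call \emph{state} the sum of all nodal updates made
so far, on all levels. A call entered at the state $v$ with the box $\hat B$
works with the functional $E(v+\cdot)-E(v)$, and keeps the state in the set
$\K:=v+\hat B$. The $\gamma$ calls issued by one parent have the same set
$\K$, which is contained in that of the parent by Lemma~\ref{lem:sub}. Hence
all states lie in $B$, and their energy decreases from $0$ to
$-\varepsilon^2$. Write $E'(v):=g+a(v,\cdot)$. By \eqref{eq:strong} and
convexity, every state $v$ satisfies
\begin{equation}\label{eq:state}
\|w\|_a+\|v\|_a\lesssim1,\qquad E'(v)(w-v)\le E(w)-E(v)\le\varepsilon^2-1.
\end{equation}

Consider a sweep in a call on level $k$ with set $\K$. Let $s\in V_k$ be its
total update, $v$ its final state, and $v^x$ the state just after the node
$x$ is visited. By \eqref{eq:strong} in one dimension, this visit lowers the
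energy by at least $\frac12s(x)^2\|\phi_{k,x}\|_a^2$. By \eqref{eq:inv},
\begin{equation}\label{eq:sweep}
\|s\|_a^2\lesssim|s|_k^2\lesssim E(v-s)-E(v)\le\varepsilon^2.
\end{equation}
Let $z\in V_k$ with $v+z\in\K$. The rest of the sweep does not change the
coefficient at $x$, so $v^x+z(x)\phi_{k,x}\in\K$. Optimality of the visit
then gives $z(x)E'(v^x)\phi_{k,x}\ge0$. Summing over $x$ and using
\eqref{eq:inv} and \eqref{eq:sweep}, we obtain
\begin{equation}\label{eq:stag}
E'(v)z\ge-\sum_{x,x'\in\Nn_k}|z(x)|\,|s(x')|\,|a(\phi_{k,x},\phi_{k,x'})|
\ge-C\varepsilon|z|_k.
\end{equation}
Take $k=l$ and $z=w-v$. Then \eqref{eq:state} and the Friedrichs inequality
give $1-\varepsilon^2\lesssim2^l\varepsilon$. This proves
$\rho_l\gtrsim4^{-l}$.

\medskip\noindent\emph{Step 2: an admissible direction on level $l-m$.}
Let $1\le m\le l$ and $\Lambda:=m2^{\mu m/2}$. In the rest of the proof,
constants are independent of $m$ and of the integer $n$ introduced in Step 3.
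Fix one of the $\gamma^m$ calls on level $l-m$, with entry state $v$ and set
$\K_{l-m}$. For $l-m<k\le l$, let $\K_k$ be the set of its ancestor on level
$k$, and let $v_k$ be the state just after the first $\nu_1$ sweeps of that
ancestor. By the definition of the cycle,
\[
\K_l=B,\qquad\K_{k-1}=v_k+R(\K_k-v_k).
\]
We transport the solution down this chain by setting
\[
w_l:=w,\qquad w_{k-1}:=v_k+M(w_k-v_k),\qquad z_k:=w_k-w_{k-1},
\]
with $M:V_k\to V_{k-1}$. Lemma~\ref{lem:sub}, applied to the box
$\K_k-v_k\subset V_k$, shows inductively that
\begin{equation}\label{eq:feas}
w_{k-1}\in\K_{k-1},\qquad z_k\in V_k,\qquad v_k+z_k\in\K_k.
\end{equation}

Estimating the limiters one at a time would lose a constant per level, so we
estimate them together. By \eqref{eq:shift}, for every $x$ there is $x'$ with
$|x-x'|\le c_0h_k$ and
\[
w_{k-1}(x)=w_k(x')+v_k(x)-v_k(x').
\]
When this identity is iterated up to level $l$, all points stay within the
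distance $r:=c_0h_{l-m}$ of the first one. Hence
\[
|w_k-w|\le\osc_rw+\sum_{i=l-m+1}^l\osc_rv_i,\qquad l-m\le k\le l.
\]
The functions $w$ and $v_i$ belong to $V_l$. Lemma~\ref{lem:osc} and
\eqref{eq:state} therefore give $\|w_k-w\|\lesssim\Lambda h_{l-m}$. The
function $y:=w_{l-m}-v\in V_{l-m}$ lies in the box of the fixed call.
Comparing it with $w-v$ in \eqref{eq:clem}, we find a constant $C_1\ge1$ such
that
\begin{equation}\label{eq:size}
\|y\|_a\le C_1\Lambda,\qquad|z_k|_k\lesssim2^m\Lambda.
\end{equation}

\medskip\noindent\emph{Step 3: the slope in this direction.}
Let $n\ge1$, and assume that
\begin{equation}\label{eq:small}
\varepsilon\le\varepsilon_0:=2^{-n/2}\gamma^{-m-n}.
\end{equation}
Since $y=w-v-\sum_kz_k$, we have
\begin{equation}\label{eq:tel}
E'(v)y=E'(v)(w-v)-\sum_{k=l-m+1}^l\big(E'(v_k)z_k+a(v-v_k,z_k)\big).
\end{equation}
The difference $v-v_k$ need not be small, but it is close to a very coarse
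function. Indeed, it is a sum of updates of complete sweeps. Write
$v-v_k=e_1+e_2$, where $e_1$ collects the sweeps on levels above $l-m-n$.
Then $e_2\in V_{l-m-n}$, with $e_2=0$ if this index is negative. The whole
cycle contains at most $(\nu_1+\nu_2)\gamma^{m+n}$ sweeps of the first kind.
So \eqref{eq:sweep} and \eqref{eq:small} give $\|e_1\|_a\lesssim2^{-n/2}$,
and \eqref{eq:state} gives $\|e_2\|_a\lesssim1$. Using \eqref{eq:inv} for
$e_1$ and \eqref{eq:scs} for $e_2$, we get
\[
|a(v-v_k,z_k)|\lesssim2^{-n/2}|z_k|_k.
\]
Moreover, $v_k$ is the final state of a sweep on level $k$. By
\eqref{eq:feas} and \eqref{eq:stag}, $E'(v_k)z_k\ge-C2^{-n/2}|z_k|_k$.
Inserting these bounds, \eqref{eq:state} and \eqref{eq:size} into
\eqref{eq:tel} yields
\begin{equation}\label{eq:slope}
E'(v)y\le-1+C_2\,m2^m\Lambda\,2^{-n/2}.
\end{equation}

\medskip\noindent\emph{Step 4: counting the calls.}
The integer $\gamma$ exceeds $2^{d-2}$, so $\gamma>2^\mu$. We can thus fix
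$m$ with $\gamma^m\ge8C_1^2\Lambda^2$. We then fix $n$ so that the right-hand
side of \eqref{eq:slope} is at most $-1/2$. Neither choice depends on $l$ or
on the problem.

Suppose that \eqref{eq:small} holds, and let $t:=1/(2C_1^2\Lambda^2)\le1$.
The function $ty$ lies in the box of the fixed call, and
\[
E(v+ty)-E(v)\le-\frac t2+\frac{t^2}2C_1^2\Lambda^2
=-\frac1{8C_1^2\Lambda^2}\le-\gamma^{-m}.
\]
This call therefore lowers the energy by at least $\rho_{l-m}\gamma^{-m}$.
The same is true of each of the $\gamma^m$ calls on level $l-m$, and these
are executed one after another. Hence $\varepsilon^2\ge\rho_{l-m}$. If
\eqref{eq:small} fails, then $\varepsilon^2>\varepsilon_0^2$. This proves
\eqref{eq:rec}.
\end{proof}

\begin{remark}
Lemma~\ref{lem:psc} with a single space transfers the complexity bound to any
symmetric form on $V_l$ that is spectrally equivalent to $a$ and can be
applied at linear cost. This includes bounded, uniformly elliptic diffusion
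coefficients. No M-matrix property is needed.
\end{remark}

\begin{lemma}\label{lem:SC}
There is a constant $c>0$ such that $S_C$ is a $(c/p)$-solver for $(W_0,a)$.
One iteration costs $O(N)$ operations.
\end{lemma}
\begin{proof}
We have $\theta_j\approx2^{(j-J)/2}$. By \eqref{eq:invW}, the splitting of
Theorem~\ref{thm:conf} satisfies the assumption of Lemma~\ref{lem:psc} with
\[
K\approx\sum_{j=0}^{J+1}2^{(J-j)/2}2^j\approx2^J\approx p,
\]
and we may take $K\ge\max_j\theta_j^{-1}$. The first claim follows from
Theorem~\ref{thm:mg}.

The stiffness matrix of $W_0$ has $O(N)$ nonzero entries. The transfer $I$
and the cycle $\MG_{L+J}$ cost $O(N)$. We restrict the functional and the box
successively from $W_j$ to $W_{j+1}$, in place. Only the entries belonging to
$Z_j$ change. By Lemma~\ref{lem:grid}, each hat function of $W_{j+1}$ is a
combination of boundedly many hat functions of $W_j$. So this step costs
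$O(\dim Z_j)$, and so does the accumulation of the corrections in the reverse
order. By \eqref{eq:dimZ}, the total is $O(N)$.
\end{proof}

\subsection{Convergence estimates: global solver}
\begin{theorem}\label{thm:main}
Let $d=2,3$ and let $\A$ satisfy \eqref{eq:dg}. There is $\rho>0$,
independent of $h$, $p$, $\alpha$, the load and the obstacles, such that the
iterates of $S_{DG}$ are feasible and satisfy
\[
\tfrac12\A(u^n-u^*,u^n-u^*)\le\En(u^n)-\En(u^*)
\le(1-\rho)^n\big(\En(u^0)-\En(u^*)\big)
\]
for every feasible $u^0$. One iteration needs one application of the matrix
of $\A$ and $O(pN)$ further operations.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:dg} and \eqref{eq:femsem}, the two subspaces and the
forms $b_B$, $b_C$ satisfy the assumption of Lemma~\ref{lem:psc} with
$K\lesssim1$. The problem in $V^B_{hp}$ is solved exactly. Since
$(1-c/p)^p\le e^{-c}$, Lemma~\ref{lem:SC} shows that $p$ iterations of $S_C$
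form a $(1-e^{-c})$-solver of cost $O(pN)$. Hence $S_{DG}$ is a $\rho$-solver
with $\rho:=(1-e^{-c})/K$. We conclude by \eqref{eq:strong} and
\eqref{eq:rate}.
\end{proof}

Omitting $V^B_{hp}$ gives the same result for the conforming spectral element
method.

\section{Sharpness of the condition on the cycle index}\label{sec:sharp}
We now show that Theorem~\ref{thm:mg} fails for all remaining values of
$\gamma$. The contact set is an array of single nodes, spaced for $d\ge3$ as
in the critical regime of \cite{CM}. The effect of Dirichlet sets that are
not resolved by the coarse grids was studied for linear multilevel methods in
\cite{KY}.

\begin{theorem}\label{thm:sharp}
Let $1\le\gamma\le2^{d-2}$ and $l\ge d$. Suppose that $T$ cycles $\MG_l$ at
least halve the energy error, for every discrete obstacle problem in $V_l$
and every feasible initial guess. Then
\[
T\gtrsim\sum_{n=1}^{\lfloor2l/d\rfloor-1}\big(2^{d-2}/\gamma\big)^n\gtrsim l.
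\]
In particular, $T\gtrsim h_l^{-2/3}$ for the V-cycle in three dimensions.
\end{theorem}
\begin{proof}
Let $j:=l-\lfloor2l/d\rfloor$, so that $h_j^{-d}h_l^{d-2}\approx1$. Let
$\chi$ be a hat function of $V_0$, and set
\[
w:=\chi-\sum_{x\in\Nn_j}\chi(x)\phi_{l,x},\qquad g:=-a(w,\cdot),\qquad
B:=\{v\in V_l:\ v=0\text{ on }\Nn_j\}.
\]
Then $w$ solves this box problem, and
$\|w\|_a^2\lesssim1+h_j^{-d}h_l^{d-2}\lesssim1$.

Start the iteration at $0$ and group the cycles into blocks of $T$, numbered
$\beta=0,1,\dots$ Block $\beta$ lowers the energy by at most $C2^{-\beta}$
and contains $(\nu_1+\nu_2)T\gamma^{l-k}$ sweeps on level $k$. Let
$c_{\beta,k}\in V_k$ be the sum of their updates. The Cauchy-Schwarz
inequality and the middle bound in \eqref{eq:sweep} give
$\sum_k\gamma^{k-l}|c_{\beta,k}|_k^2\lesssim T2^{-\beta}$. The iterates
converge to $w$. With $c_k:=\sum_\beta c_{\beta,k}$, the triangle inequality
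yields
\begin{equation}\label{eq:upper}
w=\sum_{k=0}^lc_k,\qquad\sum_kA_k^2\lesssim T,\qquad
\text{where }A_k:=\gamma^{(k-l)/2}|c_k|_k.
\end{equation}
All states lie in $B$, so every $c_k$ vanishes on $\Nn_j$. In particular,
$c_k=0$ for $k\le j$.

For $j<i<l$, let $G_i:=\bigcup_{x\in\Nn_j}\supp\phi_{i,x}$ and
$X_i:=\gamma^{(i-l)/2}h_i^{-1}\|w\|_{L^2(G_i)}$. If $j<k<i$ and $x\in\Nn_j$,
then $c_k(x)=0$ and an inverse inequality give
\[
|c_k|\lesssim h_ih_k^{-1-d/2}\|c_k\|_{L^2(\supp\phi_{k,x})}
\qquad\text{on }\supp\phi_{i,x}.
\]
Hence $\|c_k\|_{L^2(G_i)}\lesssim(h_i/h_k)^{1+d/2}\|c_k\|$. For $k\ge i$ we
use $\|c_k\|_{L^2(G_i)}\le\|c_k\|$. Since $1\le\gamma\le2^{d-2}$, these
bounds give $X_i\lesssim\sum_k2^{-|i-k|}A_k$. By Young's inequality and
\eqref{eq:upper}, $\sum_iX_i^2\lesssim T$.

It remains to bound $X_i$ from below. For $j<i<l$, the sets
$\supp\phi_{i,x}$, $x\in\Nn_j$, have disjoint interiors. The set
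$\supp\phi_{i,x}\setminus\supp\phi_{l,x}$ has measure $\approx h_i^d$, and on
it $w=\chi\ge\chi(x)\phi_{j,x}\ge2^{-d}\chi(x)$. Since
$\sum_{x\in\Nn_j}\chi(x)^2\approx h_j^{-d}$, we obtain
\[
X_i^2\gtrsim\gamma^{i-l}h_i^{d-2}h_j^{-d}
\approx\big(2^{d-2}/\gamma\big)^{l-i}.
\]
Summation over $j<i<l$ completes the proof.
\end{proof}

\begin{remark}
A single obstacle suffices. Replace the constraint by $v\ge0$ on $\Nn_j$, and
add $\Theta\sum_{x\in\Nn_j}v(x)$ to $g(v)$. The states above are bounded, so
for $\Theta$ large the derivative of $E$ at these states is positive along
every hat function that does not vanish on $\Nn_j$. By induction, the steps
along these functions are zero and all other steps are unchanged. The
iterates and the solution thus remain the same.
\end{remark}

\appendix
\section{Proof of Lemma~\ref{lem:aniso}}
In this proof the nodes of $W_j$ include those on $\partial\Omega$, so that
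$\sum_x\varphi_{j,x}=1$. For a node $x$ of $W_j$, let $\Sigma_j(x)$ be the
set of GLL nodes at which $\varphi_{j,x}>0$. Let $H_j(x)$ be the convex hull
of $w(\Sigma_j(x))$, and $o_j(x)$ its length.

If $\xi$ is a node of $W_{j-1}$ with $\varphi_{j,x}(\xi)>0$, then
$\varphi_{j,x}\ge\varphi_{j,x}(\xi)\varphi_{j-1,\xi}$, and so
$H_{j-1}(\xi)\subset H_j(x)$. By induction, $w_j(x)\in H_j(x)$; at boundary
nodes this holds because $w_j(x)=0=w(x)$. Consequently
\[
\pm(w_{j-1}-w_j)\le\sum_xo_j(x)\varphi_{j,x}
\]
at the nodes of $W_{j-1}$, and hence in all of $\Omega$. By Jensen's
inequality,
\[
\|w_{j-1}-w_j\|^2\le\sum_xo_j(x)^2\int_\Omega\varphi_{j,x}.
\]
The set $\Sigma_j(x)$ is covered by the elements $\kappa\in\T_L$ containing
$x$. So $o_j(x)$ is at most twice the largest oscillation of $w$ on one of
the sets $\Sigma_j(x)\cap\kappa$. By symmetry of $Y_j$, we also have
$\int_\Omega\varphi_{j,x}\lesssim\int_\kappa\varphi_{j,x}$ for each such
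$\kappa$. After scaling, it is enough to prove on the reference cube
$\hat\kappa=[0,1]^d$, with the same notation, that
\begin{equation}\label{eq:ref}
\sum_{x\in Y_j^d}o_j(x)^2\int_{\hat\kappa}\varphi_{j,x}
\lesssim2^j\delta_j^2\|\nabla w\|_{L^2(\hat\kappa)}^2.
\end{equation}

Let $G\subset[0,1]^k$, $1\le k\le3$, be a product of intervals of length
$\approx\delta_j$ with endpoints in $Y_0$. Let $v$ be continuous and
piecewise multilinear on the GLL grid of $G$. We claim that
\begin{equation}\label{eq:sob}
\big(\max_Gv-\min_Gv\big)^2\lesssim2^j\delta_j^{2-k}\|\nabla v\|_{L^2(G)}^2.
\end{equation}
For $k=3$, every cell has volume $\gtrsim\delta_0^3$. With $\bar v$ the mean
of $v$ on $G$, an inverse inequality and the Sobolev-Poincar\'e inequality
give
\[
\|v-\bar v\|_{L^\infty(G)}\lesssim\delta_0^{-1/2}\|v-\bar v\|_{L^6(G)}
\lesssim\delta_0^{-1/2}\|\nabla v\|_{L^2(G)},
\]
and $\delta_0^{-1}=2^j\delta_j^{-1}$. For $k<3$, we apply the same argument
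to $v$ regarded as a function on $G\times[0,\delta_j]^{3-k}$.

We split the sum in \eqref{eq:ref} into $2^d$ groups, according to which
coordinates of $x$ are $j$-outer. Within a group, write $x=(x',x'')$, where
$x'$ collects the $k$ outer coordinates. If $k=0$, then $\Sigma_j(x)=\{x\}$
and $o_j(x)=0$. Otherwise, Lemma~\ref{lem:grid} shows that
$\Sigma_j(x)\subset G_{x'}\times\{x''\}$, where $G_{x'}$ is the support of
the hat function of $x'$ on $Y_j^k$ and has sides $\approx\delta_j$. It also
shows that $\int_{\hat\kappa}\varphi_{j,x}\approx\delta_j^k\omega(x'')$,
where $\omega(x'')$ is the weight of $x''$ in the trapezoidal rule on
$Y_0^{d-k}$ (and $\omega:=1$ if $k=d$). Let $\nabla'$ be the gradient in the
outer variables. By \eqref{eq:sob},
\[
o_j(x)^2\int_{\hat\kappa}\varphi_{j,x}\lesssim
2^j\delta_j^2\,\omega(x'')\int_{G_{x'}}|\nabla'w(t,x'')|^2\,dt.
\]
The sets $G_{x'}$ have bounded overlap. For almost every $t$, the function
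$\nabla'w(t,\cdot)$ is continuous and piecewise multilinear on $Y_0^{d-k}$,
so the trapezoidal sum of its square is at most $3^{d-k}$ times the integral.
Summing over $x'$, $x''$ and the groups gives \eqref{eq:ref}.\qed

\end{document}
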